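\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\def\R{{\mathbb R}}
\def\PROB{{\mathbb P}}
\def\EXP{{\mathbb E}}
\def\IND{{\mathbb I}}
\def\PT{{\mathbf P}_T}
\def\ET{{\mathbf E}_T}
\def\ex{{\mathrm e}}
\def\dd{\,{\mathrm d}}
\newcommand{\vertk}{\stackrel{{\cal D}}{\longrightarrow}}
\newcommand{\pf}[1]{\bigskip\noindent{\bf #1}\ }
\def\qed{\hfill$\Box$\par\smallskip}

\begin{document}

\title{The limit distribution of the maximum probability Voronoi cell}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the Voronoi partition generated by $n$ independent random points with density $f$ in $\R^d$, $d\ge 2$. For positive densities with a weak continuity property, we prove a Poisson limit theorem for the number of large probability cells. Hence the maximum probability $V_n$ of a cell has a Gumbel limit law, with a centering that is free of $f$. For $d\ge3$ the nuclei are restricted to an interior window. For a convex support in the plane no restriction is needed, and
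\[
4nV_n-\ln n-\gamma(4\pi^2\ln n)^{1/3}+\tfrac12\ln\ln n+\ln(4\pi^{3/2})
\]
is asymptotically standard Gumbel, where $\gamma\approx1.42$ is defined by a quartic oscillator. To obtain this centering, we show that the area of the typical planar Poisson--Voronoi cell exceeds $a$ with a probability asymptotic to
$(8\pi^{3/2}\sqrt a)^{-1}\exp(-4a+\gamma(16\pi^2a)^{1/3})$.
\end{abstract}

\section{Introduction}

Suppose that the random points $X_1,X_2,\ldots$ of $\R^d$, $d\ge2$, are independent and have a common distribution $\mu$ with density $f$. We write $\lambda$ for Lebesgue measure, $S(x,r)$ and $S^\circ(x,r)$ for closed and open Euclidean balls, and $v_d:=\lambda(S(0,1))$. The Voronoi cell with nucleus $X_i$ is
\[
A_n(X_i):=\{z\in\R^d:\|z-X_i\|\le\|z-X_j\|\text{ for all }j\le n\}.
\]
Our subject is the limit distribution of
\[
V_n:=\max_{1\le i\le n}\mu(A_n(X_i)).
\]

The nearest neighbor ball of $X_i$ is the largest ball around $X_i$ inside $A_n(X_i)$, enlarged by the factor $2$. For the maximum probability $P_n$ of these balls, Gy\"orfi, Henze and Walk \cite{GHW} proved, under conditions on $f$, that
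\begin{equation}\label{nn}
\lim_{n\to\infty}\PROB(nP_n-\ln n\le y)=G(y):=\exp(-\ex^{-y}),\quad y\in\R.
\end{equation}
Extensions to $k$th nearest neighbors are in \cite{BSY,CHO}. For a homogeneous Poisson process, Calka and Chenavier \cite{CC} found the limit laws of the extreme inscribed and circumscribed radii of the cells. Chenavier \cite{Ch} gave a general method for extremes of tessellations, and Bonnet and Chenavier \cite{BC} treated the largest number of facets. The probability of a single cell is asymptotically distribution-free, see \cite{DGLW,GC}. We know of no limit law for the largest cell, however, even for a homogeneous Poisson process in the plane.

The obstacle is the distribution of one cell. The probability of a nearest neighbor ball has a beta distribution. For the volume of the typical cell $Z$ of a Poisson process of intensity one, the results of Hug, Reitzner and Schneider \cite{HRS} and Hug and Schneider \cite{HS} give
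\begin{equation}\label{log}
\ln\PROB(\lambda(Z)>a)=-2^da\,(1+o(1)),
\end{equation}
and they show that large cells are nearly balls. Calka, D'Errico and Enriquez \cite{CDE}, who recently found the exact tail of the circumscribed radius, describe such logarithmic asymptotics as the most precise ones known for size functionals of $Z$. Relation (\ref{log}) is too weak to place $\lambda(Z)$ in the domain of attraction of an extreme value distribution.

Section \ref{sec2} contains the Poisson and Gumbel limit theorem for large probability cells, together with the expansion of the centering sequence. Section \ref{sec3} is on the typical cell. There we refine (\ref{log}) in every dimension, and for $d=2$ we determine the tail up to a factor $1+o(1)$. As a by-product, the boundary of a large planar cell is shown to deviate from a circle by a Brownian bridge. The proofs are collected in Section \ref{sec4}. In the plane, the main step is to compare the cell with a Gibbs measure on sawtooth functions, whose transfer operator reduces to a Schr\"odinger equation. Section \ref{sec5} explains why boundary cells must be excluded in high dimensions.

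In short, large cells behave as if they were independent, just as large nearest neighbor balls do. But the many possible shapes of a large cell raise the centering in (\ref{nn}) by a term of order $(\ln n)^{(d-1)/(d+1)}$.

\section{The maximum Voronoi cell}
\label{sec2}

Let $\eta$ be a homogeneous Poisson process of intensity one in $\R^d$. The typical cell $Z$ is the Voronoi cell of $0$ with respect to $\eta\cup\{0\}$. Put
\[
W:=2^d\lambda(Z),\qquad \alpha:=\frac{d-1}{d+1}.
\]
By Theorem \ref{tail} below, $W$ has a positive density on $(0,\infty)$. We may thus define $b_n$ by
\[
\PROB(W>b_n)=1/n.
\]
This sequence depends only on $d$. For a Borel set $B$, let $V_n(B)$ be the maximum of $\mu(A_n(X_i))$ over those $i\le n$ for which $X_i\in B$, with $\max\emptyset:=0$.

\begin{theorem}\label{main}
Let $K\subset\R^d$ be a compact set on which $f$ is positive and satisfies
\begin{equation}\label{mod}
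\sup\{|f(x)-f(z)|:x,z\in K,\ \|x-z\|\le t\}=o\left(1/|\ln t|\right)\quad\text{as }t\downarrow0.
\end{equation}
Let $B\subset K$ be a Borel set with $\mu(B)>0$, and assume that either
\begin{itemize}
\item[\rm(a)] the closure of $B$ lies in the interior of $K$, or
\item[\rm(b)] $d=2$, the set $K$ is convex, and $\mu(K)=1$.
\end{itemize}
Then, for each $y\in\R$,
\begin{equation}\label{po}
\sum_{i=1}^n\IND\big\{X_i\in B,\ 2^dn\mu(A_n(X_i))>y+b_n\big\}\vertk{\rm Po}\big(\mu(B)\ex^{-y}\big),
\end{equation}
and therefore
\[
\lim_{n\to\infty}\PROB\big(2^dnV_n(B)-b_n-\ln\mu(B)\le y\big)=G(y).
\]
\end{theorem}

Condition (\ref{mod}) holds whenever $f$ is H\"older continuous on $K$. In case (a), nothing is assumed about $f$ outside $K$.

The planar centering involves a new constant. For $s\ge0$, let $E(s)$ be the lowest eigenvalue of the operator
\begin{equation}\label{osc}
-\frac{{\rm d}^2}{{\rm d}x^2}+\frac{(x^2+s)^2}{4}+3x\qquad\text{on }L^2(\R).
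\end{equation}
By the variational principle, $E$ is continuous and strictly increasing, and it tends to infinity. The trial function whose square is the normal density with mean $-1$ and variance $1/3$ gives $E(0)\le-17/12$. Hence there is exactly one $\gamma>0$ with
\[
E(\gamma)=0.
\]
A Rayleigh--Ritz calculation, which plays no role in the proofs, gives $\gamma\approx1.42$.

\begin{theorem}\label{center}
There are constants $0<c_1<c_2<\infty$, depending only on $d$, such that for large $n$
\[
c_1(\ln n)^\alpha\le b_n-\ln n\le c_2(\ln n)^\alpha .
\]
If $d=2$, then
\[
b_n=\ln n+\gamma(4\pi^2\ln n)^{1/3}-\tfrac12\ln\ln n-\ln(4\pi^{3/2})+o(1).
\]
\end{theorem}

In case (b) we may take $B=K$. For instance, for the uniform distribution on any planar convex body,
\[
\lim_{n\to\infty}\PROB\Big(4nV_n-\ln n-\gamma(4\pi^2\ln n)^{1/3}+\tfrac12\ln\ln n+\ln(4\pi^{3/2})\le y\Big)=G(y).
\]

\section{Large Voronoi cells for a homogeneous Poisson process}
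\label{sec3}

The following refinement of (\ref{log}) is the input for Theorem \ref{main}.

\begin{theorem}\label{tail}
For each $d\ge2$, the variable $W$ has a positive, continuously differentiable density $g$ on $(0,\infty)$. As $w\to\infty$,
\begin{equation}\label{ratio}
\frac{g'(w)}{g(w)}=-1+O\big(w^{-2/(d+1)}\big),\qquad \PROB(W>w+y)\sim \ex^{-y}g(w),\quad y\in\R.
\end{equation}
There are constants $0<c_3<c_4<\infty$ such that, for large $w$,
\begin{equation}\label{two}
\exp(-w+c_3w^\alpha)\le\PROB(W>w)\le\exp(-w+c_4w^\alpha).
\end{equation}
\end{theorem}

In the plane we can identify all non-vanishing terms of the exponent.

\begin{theorem}\label{sharp}
If $d=2$, then
\[
g(w)\sim\frac{1}{4\pi^{3/2}\sqrt w}\exp\big(-w+\gamma(4\pi^2w)^{1/3}\big)\quad\text{as }w\to\infty,
\]
and hence
\[
\PROB(\lambda(Z)>a)\sim\frac{1}{8\pi^{3/2}\sqrt a}\exp\big(-4a+\gamma(16\pi^2a)^{1/3}\big)\quad\text{as }a\to\infty.
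\]
\end{theorem}

The proof also yields the fluctuations around the limit shape of \cite{HRS}. Conditioning on the area refers to the version specified after (\ref{gJ}) below.

\begin{theorem}\label{shape}
Let $d=2$, and let $h(\theta)$ be the support function of $Z$ in the direction $(\cos\theta,\sin\theta)$. Given $\lambda(Z)=\pi r^2$, as $r\to\infty$,
\[
\big(h(2\pi s)-r\big)_{0\le s\le1}\vertk\sqrt{\frac\pi2}\,\Big({\mathbb B}^\circ(s)-\int_0^1{\mathbb B}^\circ(t)\dd t\Big)_{0\le s\le1}
\]
in $C[0,1]$, where ${\mathbb B}^\circ$ is a standard Brownian bridge.
\end{theorem}

In particular, the difference $\max h-\min h$ between the circumscribed and the inscribed radius converges in distribution, without any scaling, to $\sqrt{\pi/2}$ times the range of ${\mathbb B}^\circ$. For cells conditioned on many sides instead of a large area, Hilhorst \cite{Hi} found a different, smoother Gaussian process.

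\begin{remark}\rm
Let $B$ be a bounded Borel set with $\lambda(B)=1$, and let $\widetilde V_n$ be the largest volume of a Voronoi cell of $\eta$ with nucleus in $n^{1/d}B$. Then, in every dimension,
\[
\lim_{n\to\infty}\PROB(2^d\widetilde V_n-b_n\le y)=G(y).
\]
To see this, apply case (a) of Theorem \ref{main} to the uniform distribution on a large cube $K$, conditionally on the number $n'$ of points of $\eta$ in $n^{1/d}K$. We have $n'=n\lambda(K)(1+O_\PROB(n^{-1/2}))$, and $b_{n'}=b_n+\ln\lambda(K)+o_\PROB(1)$ by (\ref{ratio}). By (\ref{rad}) below, with probability tending to one the points outside $n^{1/d}K$ affect none of the cells in question.
\end{remark}

\section{Proofs}
\label{sec4}

The letters $c$ and $C$ denote positive finite constants whose values may change from line to line. For a compact convex set $Q$ containing $0$, with support function $h_Q$, the Voronoi flower is
\[
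F(Q):=\bigcup_{z\in Q}S(z,\|z\|)=\{su:\|u\|=1,\ 0\le s\le 2h_Q(u)\}.
\]
The bisector between $0$ and $x\ne0$ meets $Q$ if and only if $x\in F(Q)$. Since $2Q\subset F(Q)$, we have
\[
\Delta(Q):=\lambda(F(Q))-2^d\lambda(Q)\ge0.
\]
We abbreviate $\Delta(Z)$ to $\Delta$, and we write $N$ for the number of facets of $Z$.

\pf{Proof of Theorem \ref{tail}.}
We use the known bound
\begin{equation}\label{pm}
p_m:=\PROB(N=m)\le C^m m^{-2m/(d-1)},\quad m\ge d+1,
\end{equation}
see \cite[Section 2.2]{BC} and \cite[Chapter 5]{Bo}. The idea of combining such a bound with a separation of size and shape is taken from Bonnet, Calka and Reitzner \cite{BCR}. They obtained the exponent $\alpha$ in this way for the mean width of Poisson hyperplane cells.

Let ${\cal C}_m$ be the set of those $x=(x_1,\ldots,x_m)$ for which the Voronoi cell $Q_x$ of $0$ in $\{0,x_1,\ldots,x_m\}$ is bounded and has $m$ facets. For measurable $\varphi\ge0$, the Mecke formula gives
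\begin{equation}\label{mecke}
\EXP\varphi(Z)=\sum_{m}\frac1{m!}\int_{{\cal C}_m}\varphi(Q_x)\,\ex^{-\lambda(F(Q_x))}\dd x.
\end{equation}
Write $Q_x=w^{1/d}Q$ with $2^d\lambda(Q)=1$. By homogeneity, ${\rm d}x/m!$ is mapped to a product measure $w^{m-1}{\rm d}w\,\sigma_m({\rm d}Q)$. Hence $W$ has the density
\begin{equation}\label{gJ}
g(w)=\frac{\ex^{-w}}{w}J(w),\qquad J(w):=\sum_m w^m\int\ex^{-w\Delta(Q)}\sigma_m({\rm d}Q)>0.
\end{equation}
The conditional law $\PROB_w$ of $Z$ given $W=w$ is the law of $w^{1/d}Q$ under the measure $J(w)^{-1}\sum_mw^m\ex^{-w\Delta(Q)}\sigma_m({\rm d}Q)$. Integration over $w$ shows that
\[
p_m=(m-1)!\int(1+\Delta(Q))^{-m}\sigma_m({\rm d}Q).
\]
For $t\ge0$ and $w^*:=\max(w,2m)$, we have
\[
w^m(1+t)^m\le (w^*)^m(1+wt/w^*)^m\le (w^*)^m\ex^{wt/2}.
\]
Together with (\ref{pm}) and $1/\alpha=1+2/(d-1)$, this yields
\[
J(w)\,\EXP_w\ex^{N+\Delta/2}\le\sum_m\frac{p_m\ex^m(w^m+(2m)^m)}{(m-1)!}\le C+\sum_m\frac{(Cw)^m}{(m!)^{1/\alpha}}.
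\]
The right-hand side is finite, which justifies differentiation under the integral sign in (\ref{gJ}). Thus
\begin{equation}\label{der}
w(\ln J)'(w)=\EXP_w[N-\Delta].
\end{equation}
Since $\sum a_m^{1/\alpha}\le(\sum a_m)^{1/\alpha}$ for $a_m\ge0$, there is also a constant $C_0$ with
\begin{equation}\label{Jup}
J(w)\,\EXP_w\ex^{N+\Delta/2}\le\exp(C_0w^\alpha),\quad w\ge1.
\end{equation}

Next we bound $J$ from below. If $\eta$ avoids the ball of volume $w$ around $0$, then $W\ge w$, so $\PROB(W>w)\ge\ex^{-w}$. For large $w$ there is consequently a $w'\in[w,2w]$ with $J(w')\ge1$. Otherwise (\ref{gJ}) and (\ref{Jup}) would give $\PROB(W>w)=o(\ex^{-w})$. On $[w,2w]$ put $u(s):=C_0(2w)^\alpha-\ln J(s)$. Jensen's inequality and (\ref{Jup}) give $\EXP_s[N+\Delta/2]\le u(s)$, and so $|u'|\le2u/w$ by (\ref{der}). Hence $u(w)\le\ex^2u(w')\le Cw^\alpha$. This means that $J(w)\ge\exp(-Cw^\alpha)$, and (\ref{Jup}) turns into
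\begin{equation}\label{mom}
\EXP_w\ex^{N+\Delta/2}\le\exp(Cw^\alpha)\quad\text{for large }w.
\end{equation}
In particular $\EXP_w[N+\Delta]=O(w^\alpha)$. The first part of (\ref{ratio}) now follows from (\ref{gJ}) and (\ref{der}), and the second part by dominated convergence. The upper bound in (\ref{two}) follows from (\ref{Jup}).

For the lower bound we condition on a large inscribed ball, as Calka and Schreiber \cite{CS} do. Let $r\ge1$ and $w_0:=2^dv_dr^d$, and condition on $\eta\cap S(0,2r)=\emptyset$. A point $z$ of the shell $r<\|z\|<r+r^{-\alpha}$ belongs to $Z$ if $\eta$ avoids $S(z,\|z\|)\setminus S(0,2r)$. This set has radial thickness at most $2r^{-\alpha}$ and angular radius $O(r^{-(1+\alpha)/2})$. Its volume is thus at most
\[
Cr^{d-1-\alpha-(d-1)(1+\alpha)/2}=C.
\]
So the expected fraction of the shell covered by $Z$ is at least some $c>0$, and with probability at least $c/2$ this fraction is at least $c/2$. The volume of the shell has the order $r^{d-1-\alpha}=r^{d\alpha}$. Hence $\PROB(W>w_0+cw_0^\alpha)\ge c\,\ex^{-w_0}$, which completes the proof of (\ref{two}).
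\qed

\bigskip
Let $W_0$ be the volume of the nearest neighbor ball of $0$ in $\eta\cup\{0\}$. We need the following consequence of the shape theorem of \cite{HRS}, and include a short proof.

\begin{lemma}\label{round}
Given $W>w$, the ratio $W_0/W$ tends to $1$ in probability as $w\to\infty$.
\end{lemma}

\noindent{\bf Proof.}
By (\ref{mom}), $\Delta/W\to0$ in conditional probability. Consider convex bodies $Q_j\ni0$ with $2^d\lambda(Q_j)=1$ and $\Delta(Q_j)\to0$. They are uniformly bounded, since $v_d\|z\|^d\le\lambda(F(Q_j))$ for $z\in Q_j$. It suffices to show that each limit point $Q$ in the Hausdorff metric is a ball around $0$. We have $\Delta(Q)=0$, and hence $F(Q)=2Q$. If $\|u\|=1$ and $z\in Q$ maximizes $\langle z,u\rangle$, then $z+\|z\|u\in2Q$. This gives $\|z\|\le h_Q(u)$, so that $z=h_Q(u)u$. Thus $h_Q$ is differentiable with a radial gradient, and it is constant on the unit sphere.
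\qed

\pf{Proof of Theorem \ref{main}.}
We apply Proposition 1 of \cite{GHW}. It states that if $E_{n,1},\ldots,E_{n,n}$ are exchangeable events and, for some $\nu\in(0,\infty)$,
\begin{equation}\label{fm}
\lim_{n\to\infty}n^k\,\PROB(E_{n,1}\cap\ldots\cap E_{n,k})=\nu^k\quad\text{for every }k\ge1,
\end{equation}
then $\sum_i\IND\{E_{n,i}\}\vertk{\rm Po}(\nu)$. By Theorem \ref{tail}, we have $b_n\sim\ln n$ and
\begin{equation}\label{one}
n\,\PROB(W>y_n+b_n)\to\ex^{-y}\quad\text{whenever }y_n\to y.
\end{equation}
Fix $y$. By Lemma \ref{round}, there is a sequence $\delta_n\downarrow0$ with
\begin{equation}\label{dn}
\PROB\big(W>y-1+b_n,\ W_0<(1-\delta_n)\ln n\big)=o(1/n).
\end{equation}

\medskip\noindent{\it Localization.}
On $K$, the density lies between two positive constants. For $x\in K$ put
\[
\ell_x:=\left(\frac{\ln n}{nf(x)}\right)^{1/d}.
\]
Let $K^*:=\R^d$ in case (a) and $K^*:=K$ in case (b). The convex set $A_i:=A_n(X_i)\cap K^*$ has the same probability as $A_n(X_i)$. For each fixed $t>0$ and large $n$,
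\begin{equation}\label{rad}
\PROB\big(A_1\not\subset S^\circ(x,t\ell_x)\mid X_1=x\big)\le Cn^{-ct^d},\quad x\in B,
\end{equation}
with $c$ and $C$ independent of $t$. Indeed, on this event there is a point $z\in K^*\cap\partial S(x,t\ell_x)$ such that $S^\circ(z,t\ell_x)$ contains no sample point. The set $K^*\cap\partial S(x,t\ell_x)$ has a $(t\ell_x/2)$-net of bounded cardinality, and for some $z'$ in this net the ball $S^\circ(z',t\ell_x/2)$ is empty. This ball has $\mu$-measure at least $ct^d\ln n/n$, where in case (b) we use the convexity of $K$. The same argument gives (\ref{rad}) for $Z$, with $(\ln n)^{1/d}$ in place of $\ell_x$.

Fix $R$ so large that $v_dR^d\ge1$ and that both bounds are $o(1/n)$ for $t=R$. Call $A_i$ \emph{local} if $A_i\subset S^\circ(X_i,R\ell_{X_i})$. Put
\[
S_x:=S(x,2R\ell_x),\qquad B_n:=\{x\in B:S_x\subset K\},
\]
and let $D_x\subset S_x$ be the open ball around $x$ of volume $(1-\delta_n)\ell_x^d$. We have $\mu(B_n)\to\mu(B)$. By (\ref{mod}), uniformly in $x\in K$ and $z\in S_x\cap K$,
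\begin{equation}\label{flatf}
f(z)/f(x)=1+o(1/\ln n).
\end{equation}
Let $E_{n,i}$ be the event that $X_i\in B_n$, that $A_i$ is local, that $2^dn\mu(A_i)>y+b_n$, and that $D_{X_i}$ contains no other sample point. Given $X_i=x$, this event is determined by the sample points in $S_x$.

\medskip\noindent{\it Separated nuclei.}
Condition on $X_i=x_i\in B_n$ for $i\le k$, where the balls $S_{x_i}$ are pairwise disjoint. Let $\tilde f:=f(x_i)$ on $S_{x_i}$. Let $p$ and $\tilde p$ be the integrals of $f$ and $\tilde f$ over the union of these balls. Then $p=O(\ln n/n)$ and $n(p-\tilde p)\to0$. Compare the restriction of $\{X_{k+1},\ldots,X_n\}$ to this union with a Poisson process of intensity $n\tilde f$. At a configuration $\{z_1,\ldots,z_j\}$, the likelihood ratio is
\[
\frac{(n-k)!}{(n-k-j)!\,n^j}\,(1-p)^{n-k-j}\,\ex^{n\tilde p}\prod_{l=1}^j\frac{f(z_l)}{\tilde f(z_l)}.
\]
For fixed $L$, it tends to $1$ uniformly in $j\le L\ln n$, by (\ref{flatf}). For large $L$, the event $j>L\ln n$ has probability $o(n^{-k})$ in both models. So the probabilities of any event in the two models agree up to a factor $1+o(1)$ and an additive error $o(n^{-k})$.

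In the Poisson model the $k$ balls are independent. Magnified by the factor $(nf(x_i))^{1/d}$, each carries a process of intensity one. For a local cell, (\ref{flatf}) gives $2^dn\mu(A_i)=2^dnf(x_i)\lambda(A_i)+o(1)$. Hence (\ref{one}), (\ref{dn}) and (\ref{rad}) imply, uniformly in such $x_1,\ldots,x_k$,
\begin{equation}\label{far}
n^k\,\PROB(E_{n,1}\cap\ldots\cap E_{n,k}\mid X_1=x_1,\ldots,X_k=x_k)\to\ex^{-ky}.
\end{equation}
For $k=1$ the same comparison shows that
\begin{equation}\label{rest}
n\,\PROB\big(\{X_1\in B_n,\ 2^dn\mu(A_1)>y+b_n\}\setminus E_{n,1}\big)\to0.
\end{equation}

\medskip\noindent{\it Neighboring nuclei.}
For $X_1,\ldots,X_k\in B_n$, join $i$ and $j$ by an edge if $S_{X_i}$ meets $S_{X_j}$. By considering spanning forests, we see that the probability of obtaining a graph with $q$ components is $O((\ln n/n)^{k-q})$. Let $q<k$, and let $i$ and $j$ be adjacent. On $E_{n,i}$ we have $X_j\notin D_{X_i}$, so $D_{X_i}$ misses at least half of $D_{X_j}$. Balls from different components are disjoint, and therefore
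\[
n\mu(D_{X_1}\cup\ldots\cup D_{X_k})\ge(q+\tfrac12-o(1))\ln n.
\]
This union has to be avoided by $X_{k+1},\ldots,X_n$. The contribution to the expression in (\ref{fm}) is thus at most
\[
Cn^k(\ln n/n)^{k-q}\,n^{-q-1/2+o(1)}=n^{-1/2+o(1)}.
\]
With (\ref{far}), this proves (\ref{fm}) for $\nu=\mu(B)\ex^{-y}$. In view of (\ref{rest}), assertion (\ref{po}) follows once we know that
\begin{equation}\label{bd}
n\,\PROB\big(X_1\in B\setminus B_n,\ 2^dn\mu(A_1)>y+b_n\big)\to0.
\end{equation}
In case (a) we have $B_n=B$ for large $n$. So assume (b).

\medskip\noindent{\it Boundary cells in the plane.}
Let ${\mathbb H}$ be a closed half-plane and $Q$ a convex body with $0\in Q\subset{\mathbb H}$. Then
\begin{equation}\label{half}
\lambda(F(Q)\cap{\mathbb H})>2\lambda(Q).
\end{equation}
To see this, let $\partial{\mathbb H}$ be horizontal, and let $[s,t]$ be the chord of $Q$ at a height $z\ne0$. At this height, $F(Q)\cap{\mathbb H}$ contains the segment $[s-\sqrt{s^2+z^2},\,t+\sqrt{t^2+z^2}]$, whose length exceeds $2(t-s)$.

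By (\ref{half}) and Blaschke's selection theorem, there is an $\varepsilon\in(0,1/4)$ such that, for all such pairs with $Q\subset S(0,R)$,
\begin{equation}\label{half2}
\lambda(Q)\ge\tfrac14-\varepsilon\quad\Longrightarrow\quad\lambda(F(Q)\cap{\mathbb H})\ge\tfrac12+3\varepsilon.
\end{equation}
Call $x\in K$ \emph{flat} if $\lambda((S_x\cap{\mathbb H})\setminus K)\le\varepsilon\ell_x^2$ for some half-plane ${\mathbb H}\supset K$. Suppose that $X_1=x$ is flat, $A_1$ is local, and $4n\mu(A_1)>y+b_n$. Then $\ell_x^{-1}(A_1-x)$ has area at least $1/4-o(1)$. Let $Q$ be the convex hull of its points in the lattice $\rho{\mathbb Z}^2$. If $\rho=\rho(\varepsilon,R)$ is small and $n$ is large, then $\lambda(Q)\ge1/4-\varepsilon$. The number of possible sets $Q$ is bounded, and $X_2,\ldots,X_n$ avoid the interior of $x+\ell_xF(Q)$. By (\ref{half2}), this set has $\mu$-measure at least $(1/2+2\varepsilon-o(1))\ln n/n$. Hence a flat nucleus exceeds the threshold with conditional probability $O(n^{-1/2-\varepsilon})$. With $\ell:=(\ln n/n)^{1/2}$ we have $\mu(B\setminus B_n)=O(\ell)$, so flat points contribute $o(1)$ to (\ref{bd}).

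Now let $x$ be an interior point of $K$ that is not flat. Then $S_x$ contains a boundary point of $K$. Let $u$ be an outer unit normal there, and ${\mathbb H}$ the corresponding supporting half-plane. Suppose that all outer unit normals at points of $S_x\cap\partial K$ were within $\varepsilon/(16R^2)$ of $u$. Since the segment from $x$ to any point of $S_x\setminus K$ crosses $\partial K$ inside $S_x$, the set $(S_x\cap{\mathbb H})\setminus K$ would lie in a strip of width $\varepsilon\ell_x/(4R)$ along $\partial{\mathbb H}$. Then $x$ would be flat. So $S_x$ meets a closed boundary arc of length $O(\ell)$ along which the normal turns by at least $\varepsilon/(16R^2)$. As the total curvature is $2\pi$, a maximal disjoint family of such arcs has bounded cardinality. The points that are not flat therefore have measure $O(\ell^2)$. A cell exceeding the threshold is not contained in $S(x,\ell_x/4)$. By (\ref{rad}), these points contribute $O(n^{-c}\ln n)$ to (\ref{bd}).
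\qed

\bigskip
We now introduce the model on which the proofs of Theorems \ref{sharp} and \ref{shape} are based. It resembles the one-dimensional electron gas, for which transfer operators are classical, see \cite{Ku}.

For $T>0$, let $\Omega_T$ be the set of $T$-periodic, right-continuous functions $\zeta$ that have finitely many jumps per period, all of them upward, and slope $-1$ between the jumps. Such a \emph{sawtooth} is described by its jump points $0\le t_1<\ldots<t_m<T$ and the values $a_i=\zeta(t_i)$. Put $t_{m+1}:=t_1+T$, $a_{m+1}:=a_1$ and $\xi_i:=t_{i+1}-t_i$. The only constraints on the $a_i$ are
\begin{equation}\label{con}
a_{i+1}>a_i-\xi_i,\quad i=1,\ldots,m.
\end{equation}
We call $(a_i,\xi_i)$ the $i$th tooth. The energy of a tooth is
\begin{equation}\label{en}
H(a,\xi):=\int_0^\xi(a-t)^2\dd t=\xi\big(a^2-a\xi+\xi^2/3\big)\ge\frac{\xi(a^2+\xi^2)}{16},
\end{equation}
and the total energy is $H=H(\zeta):=\int_0^T\zeta^2\dd t$. Let $\Lambda_T$ be the measure on $\Omega_T$ which, for each $m\ge1$, equals $\prod_{i=1}^m2\xi_i\dd t_i\dd a_i$. Put
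\[
\Xi(T):=\int\ex^{-H}\dd\Lambda_T,\qquad {\rm d}\PT:=\Xi(T)^{-1}\ex^{-H}\dd\Lambda_T .
\]
We will repeatedly \emph{root} a sawtooth at one of its teeth and number the teeth from there. After summation over the $m$ possible roots, integration with respect to ${\rm d}t_1\cdots{\rm d}t_m$ becomes integration with respect to $T\dd\xi_2\cdots{\rm d}\xi_m$ over the simplex $\xi_1+\ldots+\xi_m=T$.

By (\ref{en}), there is an $s_0>\gamma$ such that
\begin{equation}\label{free}
\sup_{\xi>0}\xi\,\ex^{-H(a,\xi)/2}\le\frac C{1+a^2},\qquad
\int_\R\int_0^\infty2\xi\,\ex^{1-H(a,\xi)/2-s_0\xi}\dd\xi\dd a\le\frac12 .
\end{equation}
Drop the constraints (\ref{con}), and apply the first bound to the root and the second to the other teeth. This gives
\[
\int\ex^{m-H/2}\dd\Lambda_T\le CT\ex^{s_0T},\quad T>0.
\]
For $T\ge1$, take $m=\lceil T\rceil$ and let both $t_i$ and $t_i+a_i$ range over the interval $[(i-1)T/m,(i-\frac12)T/m]$. This gives $\Xi(T)\ge\ex^{-CT}$. Consequently,
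\begin{equation}\label{momT}
\ET\,\ex^{m+H/2}\le\ex^{CT},\quad T\ge1.
\end{equation}

\begin{proposition}\label{part}
We have $\Xi(T)\sim\ex^{\gamma T}$ as $T\to\infty$.
\end{proposition}

\noindent{\bf Proof.}
For $s\in{\mathbb C}$ put
\[
\kappa_s(a,a'):=\int_0^\infty2\xi\,\ex^{-H(a,\xi)-s\xi}\,\IND\{a'>a-\xi\}\dd\xi,\qquad \omega(a):=(1+a^2)^{-2}.
\]
By (\ref{en}), the kernel $\kappa_s(a,a')/\omega(a)$ is bounded, locally uniformly in $s$. It thus defines a Hilbert--Schmidt operator ${\cal K}_s$ on $L^2(\omega(a)\dd a)$, which is an entire function of $s$. The kernel of ${\cal K}_\gamma$ is strictly positive. By Jentzsch's theorem \cite[Sections V.5 and V.6]{Sch}, the spectral radius of ${\cal K}_\gamma$ is an algebraically simple eigenvalue with strictly positive left and right eigenfunctions, and all other eigenvalues have smaller modulus.

We first show that this spectral radius is $1$. Put $U(x):=x^3/3+\gamma x$, so that
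\[
H(a,\xi)+\gamma\xi=U(a)-U(a-\xi).
\]
Let $\varphi>0$ be the ground state of (\ref{osc}) for $s=\gamma$. It is a Schwartz function, and $\varphi''=V\varphi$ with $V:=(U')^2/4+3x$. As $x\to-\infty$, we have $\sqrt V=U'/2+3/x+O(|x|^{-3})$. The Liouville--Green approximation $\varphi\sim cV^{-1/4}\exp(\int^x\sqrt V)$ of the decaying solution \cite[Chapter 6]{Ol} yields
\begin{equation}\label{wkb}
\varphi(x)=O\big(x^2\ex^{U(x)/2}\big)\quad\text{as }x\to-\infty.
\end{equation}
Define
\[
\chi(x):=\int_{-\infty}^x\ex^{U(t)/2}\varphi(t)\dd t,\qquad\Psi:=\ex^{-U}\chi,\qquad\psi:=-\Psi'.
\]
The equation for $\varphi$ is equivalent to $\chi'''=U'\chi''+4x\chi'$. Since $U''=2x$, it follows that
\[
(U'\chi-\chi')''=2\chi.
\]
Both $U'\chi-\chi'$ and its derivative vanish at $-\infty$. Integrating twice, we get
\[
\psi(a)=\ex^{-U(a)}(U'\chi-\chi')(a)=\int_0^\infty2\xi\,\ex^{-U(a)+U(a-\xi)}\,\Psi(a-\xi)\dd\xi>0.
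\]
Since $\varphi$ is bounded, $\Psi(+\infty)=0$. By (\ref{wkb}), $\Psi$ is bounded at $-\infty$. Thus $\psi$ is integrable and $\Psi(b)=\int_b^\infty\psi$. The last display now reads
\[
\psi(a)=\int\kappa_\gamma(a,a')\psi(a')\dd a'.
\]
So $\psi/\omega$ is a bounded positive eigenfunction of ${\cal K}_\gamma$ with eigenvalue $1$. Pairing it with the positive left eigenfunction shows that the spectral radius is $1$. As this eigenvalue is simple and dominant, we also have
\begin{equation}\label{pow}
\sup_{j\ge0}\|{\cal K}_\gamma^j\|<\infty.
\end{equation}

If ${\rm Re}\,s\ge\gamma$ and $s\ne\gamma$, then $|\kappa_s|<\kappa_\gamma$ everywhere. Hence ${\cal K}_su=zu$ with $u\ne0$ implies $|z||u|<{\cal K}_\gamma|u|$, and pairing with the left eigenfunction gives $|z|<1$. Let $z_j(s)$ be the eigenvalues of ${\cal K}_s$. The regularized determinant
\[
D(s):=\prod_j(1-z_j(s))\,\ex^{z_j(s)}
\]
is entire, and $-\ln D(s)=\sum_{m\ge2}m^{-1}{\rm tr}\,{\cal K}_s^m$ when the spectral radius is less than one, see \cite[Chapter 9]{Si}. The only zero of $D$ in ${\rm Re}\,s\ge\gamma$ is $\gamma$, and this zero is simple. Indeed, the leading eigenvalue is simple and analytic near $\gamma$. By first order perturbation theory, its derivative at $\gamma$ is negative, because $\partial_s\kappa_s<0$ there and both eigenfunctions are positive.

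For real $s>\gamma$, rooting gives
\[
\int_0^\infty\ex^{-sT}\,\Xi(T)\frac{{\rm d}T}T=\sum_{m\ge1}\frac1m\int\prod_{i=1}^m\kappa_s(a_i,a_{i+1})\dd a=\int\kappa_s(a,a)\dd a-\ln D(s).
\]
The first term on the right is entire. By differentiation, the Laplace transform $\widehat\Xi(s)$ converges for ${\rm Re}\,s>\gamma$ and differs from $D'(s)/D(s)$ by an entire function. Thus $\widehat\Xi(s)-1/(s-\gamma)$ extends continuously to ${\rm Re}\,s\ge\gamma$.

Finally, multiplying all $t_i$ and $a_i$ by $\rho$ shows that
\[
\Xi(\rho T)=\Xi(T)\,\ET\big[\rho^{3m}\ex^{-(\rho^3-1)H}\big].
\]
By (\ref{momT}), there is a $C_1>0$ with $(\ln\Xi)'(T)=3\ET[m-H]/T\ge-C_1$ for $T\ge1$. We now use the Wiener--Ikehara theorem \cite[Section III.4]{Ko}. It says that a nondecreasing function $u\ge0$ satisfies $u(T)\sim\ex^{bT}$ if its Laplace transform converges for ${\rm Re}\,s>b>0$ and $\widehat u(s)-1/(s-b)$ extends continuously to ${\rm Re}\,s\ge b$. The choice $u(T)=\ex^{C_1T}\Xi(T)\IND\{T\ge1\}$ and $b=\gamma+C_1$ proves the proposition.
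\qed

\bigskip
Let $\Gamma_T(M)$ be the set of those $\zeta\in\Omega_T$ for which $m+H\le MT$, $\|\zeta\|_\infty\le M\ln T$, and each interval of length one contains at most $M\ln T$ jump points.

\begin{lemma}\label{good}
There is an $M\ge1$ such that $\PT(\Gamma_T(M))\to1$ as $T\to\infty$.
\end{lemma}

\noindent{\bf Proof.}
By (\ref{momT}), $\PT(m+H\le M_0T)\to1$ for some $M_0$. A \emph{block} consists of $j\le m$ cyclically consecutive teeth. Write $L$ for its length and $H'$ for its energy, and let $\Sigma$ be the sum of $\exp(j+H'/2-(s_0-\gamma)L)$ over all blocks. We claim that
\[
\ex^{-\gamma T}\,\Xi(T)\,\ET[\Sigma;\,m\le M_0T]\le CT^2.
\]
To prove this, root the sawtooth at the first tooth of the block, and drop all constraints (\ref{con}) that involve a tooth of the block. By (\ref{free}), the block contributes at most $C2^{-j}$. Each of the other $m-j$ teeth has the weight $2\xi\ex^{-H(a,\xi)-\gamma\xi}$. For $m>j$ they together contribute at most $C\langle1,{\cal K}_\gamma^{m-j-1}1\rangle$, which is bounded by (\ref{pow}). The factor $T$ from rooting and the sums over $j$ and $m$ give the claim.

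By Proposition \ref{part} and Markov's inequality, with probability tending to one all blocks satisfy
\[
j+H'/2\le s_0L+3\ln T.
\]
For $j=1$ and large $T$, this and (\ref{en}) give $\xi_i\le\ln T$ for all $i$. So the teeth that meet a given interval of length two form a block with $L\le2+2\ln T$. Their number and their energy are therefore $O(\ln T)$. If $|\zeta(t)|\ge1$, then $|\zeta|\ge|\zeta(t)|-1$ on one of the two unit intervals adjacent to $t$. This bounds $\|\zeta\|_\infty$.
\qed

\begin{proposition}\label{inv}
Under $\PT$, the processes $Y_T(s):=T^{-1/2}\int_0^{sT}\zeta(t)\dd t$ converge in distribution in $C[0,1]$ to $2^{-1/2}$ times a standard Brownian motion.
\end{proposition}

\noindent{\bf Proof.}
Put $\phi_i:=t_i+a_i$. Then $t+\zeta(t)=\phi_i$ on the $i$th tooth, and (\ref{con}) means that $\phi_1<\ldots<\phi_m<\phi_1+T$. Let $u$ be a $T$-periodic step function with at most $p$ jumps per period and $|u|\le\delta\le1/4$. Put $v(x):=\int_x^{x+1}u$, so that $|v'|\le2\delta\le1/2$. The map $\Theta$ that keeps the $t_i$ and replaces each $\phi_i$ with $\phi_i+v(\phi_i)$ is a bijection of $\Omega_T$. It adds the function $\tilde v(t):=v(t+\zeta(t))$ to $\zeta$. With $\Gamma:=\Gamma_T(3M)$, a change of variables gives
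\[
\PT(\Theta\Gamma)=\ET\Big[\prod_{i=1}^m(1+v'(\phi_i))\exp\Big(-\int_0^T(2\zeta\tilde v+\tilde v^2)\dd t\Big);\,\Gamma\Big].
\]
On $\Gamma$ we have $\tilde v(t)=u(t)$ and $v'(t+\zeta(t))=0$, unless $t$ is within $1+3M\ln T$ of a jump of $u$. The exceptional set has length $O(p\ln T)$ and contains $O(p\ln^2T)$ of the points $t_i$. Hence
\begin{equation}\label{lap}
\ET\Big[\exp\Big(-2\int_0^T\zeta u\dd t\Big);\,\Gamma\Big]=\exp\Big(\int_0^Tu^2\dd t+O(p\delta\ln^2T)\Big)\PT(\Theta\Gamma).
\end{equation}
Since $\Theta$ keeps the jump points and moves $\zeta$ by at most $1/4$, we have $\Theta\Gamma\supset\Gamma_T(M)$ for large $T$. So $\PT(\Theta\Gamma)$ and $\PT(\Gamma)$ tend to $1$, and it suffices to prove the proposition conditionally on $\Gamma$.

Take $u(t)=-\frac12T^{-1/2}u_0(t/T)$ with a fixed step function $u_0$ on $[0,1)$. Then (\ref{lap}) shows that the conditional mean of $\exp(\int u_0\dd Y_T)$ tends to $\exp(\frac14\int u_0^2)$. This proves convergence of the finite-dimensional distributions.

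For an interval $I$ of length $L\in[\ln^4T,T]$, take $u=\pm L^{-1/2}$ on $I$ and $u=0$ elsewhere in the period. Then (\ref{lap}) gives $\ET[(\int_I\zeta)^4;\Gamma]\le CL^2$. For $L<\ln^4T$ we have $(\int_I\zeta)^4\le CL^4\ln^4T\le CL^{3/2}T^{1/2}$ on $\Gamma$. In both cases,
\[
\ET\big[(Y_T(s)-Y_T(s'))^4;\,\Gamma\big]\le C|s-s'|^{3/2},
\]
and tightness follows from Kolmogorov's criterion.
\qed

\pf{Proof of Theorems \ref{sharp} and \ref{shape}.}
We first rewrite (\ref{mecke}) exactly in terms of $\PT$. The use of angular variables subject to one closure condition goes back to Hilhorst \cite{Hi}.

Consider an $m$-gon with $0$ in its interior, support function $h$, and outer normals at the angles $0\le\theta_1<\ldots<\theta_m<2\pi$. Put $h_i:=h(\theta_i)$. The corresponding nuclei are $x_i=2h_i(\cos\theta_i,\sin\theta_i)$, so ${\rm d}x_i=4h_i^2\dd(\ln h_i)\dd\theta_i$. The polygon has area $\frac12\int(h^2-h'^2)$, and its flower has area $2\int h^2$. Hence
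\begin{equation}\label{area}
W=2\int_0^{2\pi}(h^2-h'^2)\dd\theta,\qquad\Delta=2\int_0^{2\pi}h'^2\dd\theta.
\end{equation}
Put $\beta:=\arctan(h'/h)$, using right derivatives. Between two normals, $h$ is a multiple of a shifted cosine, so $\beta'=-1$. At the normals, $\beta$ jumps upward. Thus
\begin{equation}\label{adm}
\beta\in\Omega_{2\pi},\qquad\|\beta\|_\infty<\frac\pi2,\qquad\int_0^{2\pi}\tan\beta\dd\theta=0.
\end{equation}
Conversely, each such $\beta$ determines a polygon up to scaling, through $(\ln h)'=\tan\beta$. If a sawtooth in $\Omega_{2\pi}$ has oscillation less than $\pi$, then exactly one of its vertical translates satisfies (\ref{adm}). Indeed, the integral in (\ref{adm}) increases strictly from $-\infty$ to $\infty$ over the translates with $\|\beta\|_\infty<\pi/2$.

Fix the $\theta_i$, put $\theta_{m+1}:=\theta_1+2\pi$, and let
\[
\beta_i:=\beta(\theta_i),\qquad z_i:=\int_{\theta_i}^{\theta_{i+1}}\tan\beta\dd\theta,\qquad\tau_i:=\frac{\partial z_i}{\partial\beta_i}=\int_{\theta_i}^{\theta_{i+1}}\frac{{\rm d}\theta}{\cos^2\beta}.
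\]
The map $(\beta_i)\mapsto(z_i)$ has the Jacobian $\prod\tau_i$, and the derivative of $\sum z_i$ under a common shift of all $\beta_i$ is $\sum\tau_i$. On the surface $\sum z_i=0$ we therefore have
\[
{\rm d}z_1\cdots{\rm d}z_{m-1}=\frac{\prod\tau_i}{\sum\tau_i}\prod_{i=2}^m{\rm d}(\beta_i-\beta_1).
\]
Moreover, $z_i=\ln h_{i+1}-\ln h_i$, and ${\rm d}(\ln h_1)={\rm d}w/(2w)$ for a fixed shape. So (\ref{mecke}) becomes
\begin{equation}\label{ang}
g(w)\,\EXP_w\varphi(Z)=\frac{\ex^{-w}}{2w}\sum_m\int\varphi\,\ex^{-\Delta}\,\frac{\prod4h_i^2\tau_i}{\sum\tau_i}\prod_{i=1}^m{\rm d}\theta_i\prod_{i=2}^m{\rm d}(\beta_i-\beta_1),
\end{equation}
where the polygon is scaled to have area $w/4$. This holds for every $w$, since the computation identifies the measures $\sigma_m$.

Define $r$, $\epsilon$ and $T$ by
\[
w=4\pi r^2,\qquad2r^2\epsilon^3=1,\qquad T=2\pi/\epsilon=(4\pi^2w)^{1/3}.
\]
For $\zeta\in\Omega_T$, let $\bar\zeta$ be its mean over a period, and put $\zeta^0:=\zeta-\bar\zeta$. If $\epsilon\zeta$ has oscillation less than $\pi$, choose the constant $b$ so that
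\[
\beta(\theta):=\epsilon\zeta^0(\theta/\epsilon)+b
\]
satisfies (\ref{adm}). Let $Q_\zeta$ be the corresponding polygon of area $\pi r^2$, and put
\[
{\cal R}:=\frac{2\pi}{\sum\tau_i}\,\prod_{i=1}^m\frac{h_i^2\tau_i}{r^2\epsilon\xi_i}\;\exp\big(H(\zeta^0)-\Delta(Q_\zeta)\big).
\]
For all other $\zeta$ put ${\cal R}:=0$. Substitute $\theta_i=\epsilon t_i$ and $\beta_i-\beta_1=\epsilon(a_i-a_1)$ in (\ref{ang}). Since $4r^2\epsilon^3=2$, its right-hand side equals
\[
\frac{\ex^{-w}}{4\pi w\epsilon}\sum_m\int\varphi(Q_\zeta)\,{\cal R}\,\ex^{-H(\zeta^0)}\prod_{i=1}^m2\xi_i\dd t_i\prod_{i=2}^m{\rm d}(a_i-a_1).
\]
The product of the measure in this integral with ${\rm d}\bar\zeta$ is $\Lambda_T$, and $H(\zeta)=H(\zeta^0)+T\bar\zeta^2$. Integration over $\bar\zeta$ produces the factor $\sqrt{\pi/T}$. Since $\epsilon^{-1}\sqrt{T/\pi}=\sqrt{w/\pi}$, we arrive at the identity
\begin{equation}\label{exact}
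g(w)\,\EXP_w\varphi(Z)=\frac{\ex^{-w}\,\Xi(T)}{4\pi^{3/2}\sqrt w}\;\ET\big[{\cal R}\,\varphi(Q_\zeta)\big].
\end{equation}
We are going to prove that
\begin{equation}\label{L1}
\lim_{T\to\infty}\ET|{\cal R}-1|=0.
\end{equation}

Let $\Gamma':=\{m+H(\zeta^0)\le M'T\}$ with a large constant $M'$. This may also be read as an event for the polygon. By (\ref{momT}), $\PT(\Gamma')\to1$. We also have $\PROB_w(\Gamma')\to1$. Indeed, (\ref{mom}) shows that $N+\Delta\le CT$ with $\PROB_w$-probability tending to one. On this event, the oscillation of $h$ is $O(\sqrt T)$ by (\ref{area}). Since $\max h\ge r$ and $r$ has the order $T^{3/2}$, we get $h\ge r/2$ for large $T$. Therefore
\[
H(\zeta^0)\le2r^2\int_0^{2\pi}\beta^2\dd\theta\le2r^2\int_0^{2\pi}(h'/h)^2\dd\theta\le4\Delta .
\]

The following estimates are uniform on $\Gamma'$. We have $\|\zeta^0\|_\infty\le T$, and $\zeta^0$ decreases at most at unit speed. Hence $\|\zeta^0\|_\infty^3\le3H(\zeta^0)=O(T)$, and $Q_\zeta$ is defined for large $T$. As $\beta$ takes both signs, $|b|\le\epsilon\|\zeta^0\|_\infty$, and so $\|\beta\|_\infty=O(T^{-2/3})$. From $2\pi b=\int(\beta-\tan\beta)$ we get
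\[
|b|\le\|\tan\beta-\beta\|_\infty=O(T^{-2}),
\]
whence
\begin{equation}\label{b2}
2r^2\int_0^{2\pi}\beta^2\dd\theta=H(\zeta^0)+4\pi r^2b^2=H(\zeta^0)+O(1/T).
\end{equation}
Let $Y$ be the periodic primitive of $\zeta^0$ with mean zero. By the Cauchy--Schwarz inequality, $\|Y\|_\infty=O(T)$. Integration of $(\ln h)'=\tan\beta$ shows that $\ln h(\theta)-\epsilon^2Y(\theta/\epsilon)$ is constant up to $O(T^{-2})$. The constant is determined by the relation $2\pi r^2=\int h^2(1-\tan^2\beta)$. Here $\int\tan^2\beta=O(T^{-2})$ by (\ref{b2}), while $\epsilon^2Y$ is $O(1/T)$ and has mean zero. Thus
\begin{equation}\label{lnh}
\ln\big(h(\theta)/r\big)=\epsilon^2Y(\theta/\epsilon)+O(T^{-2}).
\end{equation}
Furthermore, $\tau_i=\epsilon\xi_i(1+O(T^{-4/3}))$. From (\ref{area}) and (\ref{lnh}) we obtain
\[
\Delta(Q_\zeta)=2\int_0^{2\pi}h^2\tan^2\beta\dd\theta=\Big(1+O\big(T^{-4/3}+T^{-2}\|Y\|_\infty\big)\Big)\,2r^2\int_0^{2\pi}\beta^2\dd\theta.
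\]
Since $m+H(\zeta^0)=O(T)$, these estimates combine to
\[
\ln{\cal R}=O\big(T^{-1/3}+\|Y\|_\infty/T\big)\quad\text{on }\Gamma'.
\]
So ${\cal R}$ is bounded on $\Gamma'$, and by Proposition \ref{inv} it tends to $1$ in $\PT$-probability. Hence $\ET[|{\cal R}-1|;\Gamma']\to0$. By (\ref{exact}), $\ET[{\cal R};\Gamma']=\PROB_w(\Gamma')\,\ET{\cal R}$. It follows that $\ET{\cal R}\to1$, and (\ref{L1}) is proved.

Theorem \ref{sharp} follows from (\ref{exact}) with $\varphi=1$, together with (\ref{L1}), Proposition \ref{part} and (\ref{ratio}).

By (\ref{exact}) and (\ref{L1}), the total variation distance between $\PROB_w$ and the law of $Q_\zeta$ under $\PT(\,\cdot\mid\Gamma')$ tends to zero. Since $r\epsilon^2\sqrt T=\sqrt\pi$, relation (\ref{lnh}) gives
\[
h(2\pi s)-r=\sqrt\pi\,T^{-1/2}Y(sT)+O(T^{-1/2})\quad\text{on }\Gamma'.
\]
The function $T^{-1/2}Y(sT)$ equals $Y_T(s)-sY_T(1)$ minus its mean over $[0,1]$. So Theorem \ref{shape} follows from Proposition \ref{inv}.
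\qed

\pf{Proof of Theorem \ref{center}.}
By (\ref{two}), we have $c_3b_n^\alpha\le b_n-\ln n\le c_4b_n^\alpha$ for large $n$, which gives the first assertion. For $d=2$, Theorem \ref{sharp} and (\ref{ratio}) yield
\[
\ln n=b_n-\gamma(4\pi^2b_n)^{1/3}+\tfrac12\ln b_n+\ln(4\pi^{3/2})+o(1).
\]
By the first assertion, $b_n^{1/3}-(\ln n)^{1/3}\to0$ and $\ln b_n-\ln\ln n\to0$.
\qed

\section{Discussion on conditions (a) and (b)}
\label{sec5}

For nearest neighbor balls, measuring size by probability removes the boundary effects. By case (b) of Theorem \ref{main}, the same is true for planar Voronoi cells. It is false in high dimensions, as the uniform distribution on $[0,1]^d$ shows.

Let $p_d(t)$ be the fraction of the unit ball on which the first coordinate is at least $-t$. Fix $0<\kappa<(d-1)/d$, put $t:=d^{-1/2}$, and define $\rho$ by
\[
2^dnv_d\rho^dp_d(t/2)=\kappa\ln n.
\]
There are $n^{(d-1)/d-o(1)}$ disjoint balls of radius $2\rho$ that meet only one given face of the cube and have their centers in the cube, at distance $t\rho$ from this face. With a probability asymptotic to $v_dn^{-\kappa}$, such a ball contains exactly one sample point, and this point is within $n^{-1/d}$ of the center. For two balls, the joint probability is asymptotic to $v_d^2n^{-2\kappa}$. By Chebyshev's inequality, one of these events occurs with probability tending to one. The corresponding cell contains the concentric ball of radius $(1-o(1))\rho$, so that
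\[
2^dnV_n\ge(1-o(1))\,\kappa\,\frac{p_d(t)}{p_d(t/2)}\,\ln n.
\]
As $d\to\infty$, the fraction tends to the ratio of the values of the standard normal distribution function at $1$ and at $1/2$, which exceeds $1.2$. For every sufficiently large $d$ we thus have $\PROB(2^dnV_n>1.1\ln n)\to1$, whereas $b_n\sim\ln n$. Hence the window in case (a) cannot be omitted in general.

For $d\ge3$ we leave two questions open. The first is to find the limit law of $V_n$ when boundary cells dominate. The second is whether $(b_n-\ln n)/(\ln n)^\alpha$ converges, as it does in the plane.

\end{document}
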